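# Minimizing $k$-Submodular Functions of Bounded Degree Is Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complexity of minimizing $k$-submodular functions. The cases $k=1$ and $k=2$, the submodular and bisubmodular functions, are solvable in polynomial time. For every $k\ge3$ we show that the problem is NP-hard under randomized reductions, even if the function is given explicitly as a sum of terms of bounded arity. So the known tractability of sums of $k$-submodular terms fails when only the sum is $k$-submodular.

Under standard complexity assumptions this answers two questions of Huber and Kolmogorov: there is no polynomial-time minimization algorithm, and the $k$-submodular polyhedron is not well-characterized. When $k$ is part of the input, we show that arity two is tractable and arity three is hard.

## 1 Introduction

Many tractable problems in combinatorial optimization owe their tractability to a discrete form of convexity. For each such notion one would like to know whether it yields an algorithm by itself, or only together with a suitable decomposition of the objective.

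**Submodular and bisubmodular functions** need no decomposition. They can be minimized in polynomial time from a value oracle [GLS, Qi, FI], and their minima have short certificates.

**This work: $k$-submodular functions of bounded degree.** The $k$-submodular functions are defined on products of stars with $k$ leaves, and $k=1,2$ gives the two classes above. They are used as relaxations in computer vision [GK] and in parameterized algorithms [IWY]. Huber and Kolmogorov [HK] proved a Min-Max-Theorem for them. They asked whether these functions can be minimized in polynomial or pseudo-polynomial time, and whether the associated polyhedron is well-characterized. The minimization question goes back to [Kol].

We consider functions of *bounded degree*, that is, explicit sums of terms of bounded arity. The sum is promised to be $k$-submodular, but the terms are arbitrary.

**Our contributions** are the following.

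1. For every $k\ge3$, minimizing such functions is NP-hard under randomized reductions. This holds for polynomially bounded integer values, and even if an error of a constant fraction of $\max|f|$ is allowed (Sections 3 and 4).
2. When $k$ is part of the input, degree two is solvable in polynomial time. Degree three is not, unless NP has randomized quasi-polynomial algorithms (Section 5).
3. For $k\ge 3$ the $k$-submodular polyhedron is not well-characterized unless the polynomial hierarchy collapses (Section 6).
4. Unless $\mathrm{NP}=\mathrm{RP}$, strongly tree-submodular minimization is tractable exactly for binary trees (Section 7).

The reduction charges a price for each coordinate that is set to a leaf. It pays a reward for agreement, beyond a threshold, with an encoding of a satisfying assignment. For the reward to exceed the price while the function stays $k$-submodular, the threshold must be below $1/2$. It must also be above $1/k$, the agreement of unrelated words. Both are possible when $k\ge3$. The main difficulty is to pay the reward through local terms that do not know the assignment.

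**Related work: VCSPs and multimorphisms.** If every term is $k$-submodular, the basic linear programming relaxation is exact [TZ, KTZ]. The theory of valued constraint satisfaction imposes multimorphisms term by term in this way. Our result shows that this is essential: a multimorphism that makes a language tractable need not help when only the whole objective admits it.

**Related work: probabilistically checkable proofs.** Dobzinski and Vondrák [DV] used list-decodable codes to hide a unique satisfying assignment in a submodular function, and so obtained hardness of *maximization*. We borrow this idea. Their functions are evaluated by a decoding algorithm; to get bounded degree we need a probabilistically checkable proof.

Its ingredients are known: composition, curves and Hadamard codes [AS, ALMSS], vanishing certificates [BS], long codes [BGS], and the list-decoding analysis of low-error proofs [MR, DH]. We arrange them so that small parts of a test certify their own correctness, even after conditioning on any one queried location. Related requirements appear for relaxed locally correctable codes [GRR] and for smooth and strong proofs [Par].

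**Recent related work.** A polynomial-time algorithm for submodular minimization on modular *lattices* has been announced in [ML]. The domain of a $k$-submodular function with $k\ge 2$ is only a semilattice.

## 2 Definitions and Notations

Let $\mathfrak T$ be the star with root $\mathbf o$ and leaf set $\mathfrak L=\{1,\dots,k\}$. The operations $\sqcap,\sqcup$ are commutative and idempotent, and for distinct leaves $a,a'$
$$a\sqcap a'=a\sqcup a'=\mathbf o,\qquad a\sqcap\mathbf o=\mathbf o,\qquad a\sqcup\mathbf o=a.$$
They act componentwise on $\mathfrak T^n$, and $\mathbf 0=(\mathbf o,\dots,\mathbf o)$. A function $f:\mathfrak T^n\to\mathbb R$ is *$k$-submodular* if
$$f(T\sqcap U)+f(T\sqcup U)\le f(T)+f(U)\qquad\text{for all }T,U.$$

An *orthant* allows only $\mathbf o$ and one fixed leaf in each coordinate. We identify it with the subsets of $[n]$. If $T_i=\mathbf o$, let $\Delta_{i,a}f(T)$ be the change in $f$ when $T_i$ is set to $a$.

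**Proposition 1** ([HK, Section 5], [WZ]). *A function $f$ is $k$-submodular if and only if it is submodular on every orthant and*
$$\Delta_{i,a}f(T)+\Delta_{i,a'}f(T)\ge0 \tag{1}$$
*whenever $T_i=\mathbf o$ and $a,a'$ are distinct leaves.*

A function of *degree at most $D$* is a sum of terms that each depend on at most $D$ coordinates. It is given by the tables of these terms. A minimization algorithm has to be correct only on $k$-submodular inputs. We write $x^+=\max(x,0)$.

We use two standard facts.

- *Schwartz–Zippel.* A nonzero polynomial of total degree $d$ vanishes on at most a $d/c$ fraction of a product of sets of size at least $c$.
- *Valiant–Vazirani* [VV]. There is a randomized polynomial-time map on Boolean circuits that preserves unsatisfiability. It turns a satisfiable circuit with $N$ inputs into one with exactly one satisfying input with probability $\Omega(1/N)$.

## 3 Hardness Theorem for $k$-Submodular Functions

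### 3.1 The Hardness Theorem

**Theorem 1.** *There is a constant $D$ such that, for every $k\ge3$, a deterministic polynomial-time algorithm maps each Boolean circuit $C$ to a function $f:\mathfrak T^n\to\mathbb Z$ of degree at most $D$, with polynomially bounded values and $f(\mathbf 0)=0$, that has the following properties.*

1. *If $C$ is unsatisfiable, then $f$ is $k$-submodular and $f(T)>0$ for all $T\neq\mathbf 0$.*
2. *If $C$ has exactly one satisfying input, then $f$ is $k$-submodular and $\min f\le-\frac1{18}\max|f|<0$.*

With the Valiant–Vazirani map this gives the following.

**Corollary 1.** *Let $k\ge3$. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time or pseudo-polynomial-time algorithm minimizes $k$-submodular functions of degree at most $D$. In particular, there is then no such algorithm in the value oracle model.*

In this section we derive Theorem 1 from Proposition 2 below, which is proved in Section 4.

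### 3.2 Properties of Test Systems

Fix $r\ge3$ and consider the complete $r$-ary tree of depth $\ell$. Its end nodes, the elements of $[r]^\ell$, are called *positions*. A *frame* is a set of $3^\ell$ positions obtained by choosing three children of the root, three children of each of these, and so on.

**Definition 1.** A *test system* of depth $\ell$ consists of a set of *sites* and a nonempty multiset $\mathfrak E$ of *tests*. Each site $v$ belongs to one position and has its own finite set $W_v$ of *labels*. A test contains one site for each position. For any two of its sites, it declares which pairs of their labels are *compatible*. A *witness* of a test is a set of pairwise compatible labels, one for each position of a frame.

Let $N_v$ be the number of tests containing $v$. We discard sites with $N_v=0$.

**Proposition 2.** *Fix $r\ge3$, $L\ge1$, $\varepsilon>0$ and $\ell\in\{1,3\}$. From a circuit $C$ of size $s$ one can construct a test system of depth $\ell$ with $s^{O(1)}$ tests. For $\ell=3$ this takes polynomial time and the label sets have bounded size. For $\ell=1$ the time and the label sets are bounded by $2^{\operatorname{polylog}s}$.*

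*If $C$ has at most one satisfying input, then some labels can be designated as* true *so that the following hold.*

1. *If $C$ is unsatisfiable, no label is true. Otherwise every site has exactly one true label, and in every test the true labels are pairwise compatible.*
2. *Choose a list of at most $L$ labels at every site. Then, for every site $v_0$, at most $\varepsilon N_{v_0}$ of the tests containing $v_0$ have a witness whose labels are all listed but not all true.*

Property 2 is needed for every site, and not only on average, because (1) must hold in every coordinate.

For the rest of this section let $\ell=3$, and let $C$ have at most one satisfying input. We first give each test a reward function.

**Lemma 1.** *From a test $e$ one can compute a monotone supermodular function $G_e$ on the sets of labels of its sites, with $G_e(\emptyset)=0$, such that:*

1. *$G_e(S)\le r^32^{|S|}$ for all $S$.*
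2. *If $C$ is satisfiable, the set of true labels has value $r^3-6r^2$, provided $r\ge6$.*
3. *If all witnesses in $S$ consist of true labels, then $G_e(S)-G_e(S\setminus\{\lambda\})$ is at most $1$ for true $\lambda\in S$ and is $0$ for all other $\lambda\in S$.*

*Proof.* For $P\subseteq[r]^3$ let $P_{ij}$ consist of the elements of $P$ that begin with $(i,j)$, and put
$$\Psi(P)=\Big(\sum_i\Big(\sum_j\big(|P_{ij}|-2\big)^+-2r\Big)^+-2r^2\Big)^+ .$$
A nondecreasing convex function of a monotone supermodular function is again monotone and supermodular. So $\Psi$ has both properties. Its marginal values are at most $1$, and $\Psi([r]^3)=r^3-6r^2$ for $r\ge 6$.

Each bracket can be positive only if at least three of its summands or elements contribute. Hence deleting from $P$ the positions that lie in no frame contained in $P$ does not change $\Psi(P)$.

The *core* of $S$ is the union of the witnesses contained in $S$. Call $S$ *clean* if the labels in its core belong to different positions and are pairwise compatible. Subsets of clean sets are clean. For clean $S$ let $G_e(S)$ be the value of $\Psi$ on the positions of the core. Otherwise let $G_e(S)=r^32^{|S|}$.

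For distinct $\lambda,\lambda'\notin S$ we check that
$$G_e(S\cup\{\lambda,\lambda'\})+G_e(S)\ge G_e(S\cup\{\lambda\})+G_e(S\cup\{\lambda'\}).$$
If $S\cup\{\lambda,\lambda'\}$ is not clean, the first term alone is at least the right-hand side. Suppose it is clean, with core $Z$. Then every subset $S'$ has as its value $\Psi$ of the positions of $S'\cap Z$, and the inequality follows from that for $\Psi$.

Thus $G_e$ is supermodular. It is nonnegative and vanishes at $\emptyset$, so it is monotone. Properties 1 and 2 are immediate. In property 3 the set $S$ is clean and its core contains only true labels, which gives the claim. ∎

Next we express labels by three leaves. Let $K$ bound the sizes of the label sets, identify each $W_v$ with a subset of $[K]$, and put $B=3^K$. The coordinates of $f$ are the pairs $(v,h)$, where $v$ is a site and $h:[K]\to\{1,2,3\}$. For $\lambda\in W_v$ define the *agreement* and the *score* by
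$$A_{v,\lambda}(T)=\tfrac1B\,\big|\{h: T_{(v,h)}=h(\lambda)\}\big|,\qquad \sigma_{v,\lambda}(T)=\tfrac53\big(A_{v,\lambda}(T)-\tfrac25\big)^+ .$$
The scores lie in $[0,1]$. They are monotone and supermodular on every orthant.

**Lemma 2.** *For every $T$ and $v$, at most $150$ labels of $v$ have positive score.*

*Proof.* Consider functions of $(h,a)$ with $a\in\{1,2,3\}$, under the inner product that averages over $h$ and sums over $a$. The functions $u_\lambda(h,a)=[h(\lambda)=a]-\frac13$ are orthogonal and have squared norm $\frac23$. The function $[T_{(v,h)}=a]$ has norm at most $1$. Its inner product with $u_\lambda$ is at least $A_{v,\lambda}(T)-\frac13$, which exceeds $\frac1{15}$ if the score is positive. By Bessel's inequality there are at most $\frac23\cdot15^2=150$ such labels. ∎

### 3.3 Proof of Theorem 1

Put $r=120$ and $M=r^32^{150r^3}$. Apply Proposition 2 with $L=150$ and $\varepsilon=1/(3750M)$.

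Let $\widehat G_e(\sigma)$ be the multilinear extension of $G_e$. This is the expected value of $G_e$ when each label $\lambda$ of each site $v$ of $e$ is included independently with probability $\sigma_{v,\lambda}$. Define
$$R(T)=\sum_{e\in\mathfrak E}\widehat G_e(\sigma(T)),\qquad \theta_v=\frac{9N_v}{10B},\qquad f(T)=\sum_{(v,h):\,T_{(v,h)}\ne\mathbf o}\theta_v\;-\;R(T).$$
This function has degree at most $D=r^3B$, satisfies $f(\mathbf 0)=0$, and can be written down in polynomial time. Multiplying it by a constant makes its values polynomially bounded integers.

*Orthants.* By Lemma 1, all first and second partial derivatives of $\widehat G_e$ are nonnegative on the unit cube. In an orthant, let a set have score vector $\sigma$, and let two single additions increase this vector by $p\ge0$ and $p'\ge0$. Both additions together increase it by at least $p+p'$. Also
$$\widehat G_e(\sigma+p+p')+\widehat G_e(\sigma)\ge\widehat G_e(\sigma+p)+\widehat G_e(\sigma+p').$$
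So $R$ is monotone and supermodular on every orthant, and $f$ is submodular there.

*Inequality (1).* Let $i=(v,h)$ and $T_i=\mathbf o$, and let $T'$ arise from $T$ by setting coordinate $i$ to $a$. List at each site the labels with positive score in $T'$. By Lemma 2 these lists have size at most $L$. Let $S_e$ be the set of listed labels in the test $e$.

In passing from $T$ to $T'$, only the scores of listed labels $\lambda$ of $v$ with $h(\lambda)=a$ change, each by at most $5/(3B)$. By supermodularity, the corresponding partial derivative of $\widehat G_e$ on the segment from $\sigma(T)$ to $\sigma(T')$ is at most $G_e(S_e)-G_e(S_e\setminus\{\lambda\})$.

This difference is always at most $M$. By Proposition 2 and Lemma 1, it is at most $[\lambda\text{ is true}]$ for all but $\varepsilon N_v$ of the tests containing $v$. Since $L\varepsilon M=\frac1{25}$, we get
$$0\le\Delta_{i,a}R(T)\le\frac{5N_v}{3B}\Big([\,v\text{ has a true label }\lambda\text{ with }h(\lambda)=a\,]+\frac1{25}\Big). \tag{2}$$
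The indicator equals $1$ for at most one leaf. For $a\ne a'$ it follows that
$$\Delta_{i,a}R(T)+\Delta_{i,a'}R(T)\le\frac{5N_v}{3B}\cdot\frac{27}{25}=2\theta_v .$$
This is (1), so $f$ is $k$-submodular by Proposition 1.

*The minimum.* If $C$ is unsatisfiable, then (2) gives $\Delta_{i,a}R\le N_v/(15B)<\theta_v$. Hence $f(T)>0$ for $T\ne\mathbf 0$.

Otherwise let $T^*_{(v,h)}$ be the value of $h$ at the true label of $v$. True labels have score $1$. All others have agreement $\frac13$ and score $0$. Therefore
$$f(T^*)=|\mathfrak E|\big(\tfrac9{10}r^3-r^3+6r^2\big)=-\tfrac1{20}r^3|\mathfrak E|.$$
Finally, (2) gives $|\Delta_{i,a}f|\le\theta_v$, so $\max|f|\le\frac9{10}r^3|\mathfrak E|$. ∎

## 4 Construction of the Test Systems

Throughout this section $F$ is a field of characteristic two with $q$ elements.

### 4.1 Polynomial Encodings

**Definition 2.** An *$(m,d,t)$-encoding* of $W\subseteq\{0,1\}^N$ consists of:

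- polynomials $g_x$ ($x\in W$) in $m$ variables, of degree at most $d$;
- points $\iota_1,\dots,\iota_N\in F^m$ with $g_x(\iota_i)=x_i$;
- for each $z\in F^m$ a *check*, which is a list of $t$ points and at most $t$ quadratic equations on the values at these points.

Every $g_x$ must pass all checks. Every other polynomial of degree at most $d$ may pass at most a $3d/q$ fraction of them.

The next lemma is the usual arithmetization. We include the proof because each $x$ must have exactly one accepted polynomial.

**Lemma 3.** *Let $W$ be the set accepted by a circuit of size at most $s$. It has encodings with each of the following parameters, which depend only on $s$:*

(i) *$m=O(\log s/\log\log s)$ and $d,t=O(\log^3s)$;*

(ii) *$m=O(s^2)$, $d=1$ and $t=5$.*

*They exist whenever $q>d$. The points $\iota_i$ and each check can be computed in time polynomial in $s$ and $q$.*

*Proof.* Use NAND gates. Take one unknown per wire and at least one padding unknown. Impose the equations

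- $x_ix_i+x_i=0$ for each input $i$;
- $x_ix_j+x_l=1$ for each gate with inputs $i,j$ and output $l$;
- $x_ox_j+x_o=1$ for the output wire $o$ and each padding unknown $j$.

The solutions over $F$ are Boolean and correspond bijectively to $W$.

(i) Fix $H\subseteq F$ of size $h=\lceil\log s\rceil$. Index the unknowns by $H^{m_0}$, where $m_0=O(\log s/\log\log s)$. Write $\xi=(\xi',\xi'',\xi''')\in F^{3m_0}$. Let $\chi$ and $\chi'$ have individual degrees below $h$ and interpolate, on $H^{3m_0}$, the indicator of the triples that carry an equation and the right-hand sides of these equations (zero for other triples). The values of a polynomial $A$ on $H^{m_0}$ solve the system exactly when
$$E_A(\xi)=\chi(\xi)\big(A(\xi')A(\xi'')+A(\xi''')\big)+\chi'(\xi)$$
vanishes on $H^{3m_0}$.

Fix distinct $c_0,\dots,c_{3m_0}\in F$. For a polynomial $g(\xi_0,\xi)$ put $Q_j=g(c_j,\cdot)$ and $A=Q_0(\cdot,0,0)$. Require that:

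- $g$ has degree at most $3m_0$ in $\xi_0$;
- $Q_0$ depends only on $\xi'$ and has individual degrees below $h$;
- for $j\ge1$, $Q_j$ has degree below $h$ in each of $\xi_1,\dots,\xi_{j-1}$;
- $E_A=\sum_{j\ge1}Q_j\prod_{c\in H}(\xi_j-c)$.

Successive division with remainder shows that such $Q_1,\dots,Q_{3m_0}$ exist exactly when $E_A$ vanishes on $H^{3m_0}$, and that they are then unique. So each $x\in W$ gives exactly one polynomial $g_x$, of degree at most $d=O(m_0h)$.

A bound on the degree in one variable is equivalent to the Lagrange interpolation identity in that variable. All requirements are therefore identities in $(\xi_0,\xi)$, which together involve $O(m_0^2h)$ values of $g$. If $\deg g\le d$, they have degree at most $3d$. The check $z$ tests them at $z$, and Schwartz–Zippel gives the required bound.

(ii) With $S$ unknowns, let
$$g_x(a,Y)=\sum_i a_ix_i+\sum_{i,j}Y_{ij}x_ix_j\qquad\text{on }F^{S+S^2}.$$
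From $z$ read two vectors $a,a'\in F^S$ and one coefficient per equation. Check that $g(0)=0$ and $g(a,0)\,g(a',0)=g(0,a\otimes a')$. Also check the corresponding linear combination of the equations, which needs one value of $g$. For affine $g$ these are identities of degree at most two in $z$, and only the $g_x$ satisfy all of them. ∎

We use the line-point test of Harsha, Kumar, Saptharishi and Sudan [HKSS] in the following form. There is an absolute constant $c_0>0$ with this property. Let $P:F^m\to F$, and assign to each line a polynomial of degree at most $d$. Suppose that, for a random point on a random line, this polynomial agrees with $P$ with probability at least $\delta>\delta_0>(d/q)^{c_0}$. Then some $m$-variate polynomial of degree at most $d$ agrees with $P$ on at least a $\delta-\delta_0$ fraction of $F^m$. The bound does not depend on $m$.

**Lemma 4.** *Let $\delta>0$, and let $q/d$ be large enough in terms of $\delta$. For every $P:F^m\to F$ there is a set $\Gamma$ of $O(1/\delta)$ polynomials of degree at most $d$ with the following property. Let $(a,y)$ be uniform in $F^{2m}$, let $Q$ be a random univariate polynomial of degree at most $d$, and let $u\in F$ be uniform and independent of $(a,y,Q)$. Then, for $p=a+uy$,*
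$$\Pr\big[\,Q(u)=P(p)\text{ and }g(p)\ne P(p)\text{ for all }g\in\Gamma\,\big]\le\delta .$$

*Proof.* Let $\Gamma$ consist of the polynomials that agree with $P$ on at least a $\delta/4$ fraction of the points. Two of them agree on at most a $d/q$ fraction, so $|\Gamma|=O(1/\delta)$ by inclusion–exclusion.

Wherever $P$ agrees with a member of $\Gamma$, replace its value by that of $\xi_1^{d+1}$. Every polynomial of degree at most $d$ agrees with the new function on at most a $\delta/4+(d+1)/q$ fraction. If the probability in the lemma exceeded $\delta$, some assignment of polynomials to lines would agree with the new function with probability at least $\delta-1/q$. This contradicts the theorem above with $\delta_0=\delta/4$. ∎

### 4.2 The Tests

We describe a random test; $\mathfrak E$ contains one test for each outcome. All choices are uniform and independent. A node counts as lying below itself.

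The test is built from the root downwards. Each node $\nu$ receives a set $W_\nu$ of bit strings, and at the root this is the set of satisfying inputs of $C$. For each position $\alpha$ below $\nu$ and each position $\beta$ not below $\nu$, the node also receives a *request* $I^\nu_{\alpha\beta}$, which is a tuple of coordinates of these strings.

At an inner node $\nu$ we take an encoding of $W_\nu$ and perform three steps. The field, the parameters $m,d,t$, and a constant $b$ depend only on the depth of $\nu$. They are chosen in Section 4.3.

**Step 1: meeting points.** For each unordered pair $\{\alpha,\beta\}$ of positions below different children of $\nu$, choose a point $p_{\alpha\beta}\in F^m$ and an $\mathbb F_2$-linear map $\varphi_{\alpha\beta}:F\to\mathbb F_2^b$. Choose one further point $p_\nu$, which is used only in Section 5. The *meeting points* of a child $\mu$ are $p_\nu$ and the points $p_{\alpha\beta}$ with $\alpha$ below $\mu$. Their number is a constant $J$.

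**Step 2: surfaces.** For each child $\mu$ choose $z,y\in F^m$. The *anchors* of $\mu$ are the $t$ points of the check $z$, followed by the points $\iota_i$ for all entries $i$ of the requests $I^\nu_{\alpha\beta}$ with $\alpha$ below $\mu$. Their number is $t'=t+O(1)$.

Fix distinct $a_1,\dots,a_{t'}\in F$ and disjoint sets $F_1,\dots,F_J$, each consisting of at least $q/(2J)$ other elements. For the $\kappa$-th meeting point of $\mu$ choose a *parameter* in $F_\kappa\times F$. The parameter of $p_{\alpha\beta}$ is denoted by $w_{\alpha\beta}$ on the side of $\alpha$ and by $w_{\beta\alpha}$ on the side of $\beta$.

There is a unique curve $\gamma:F\to F^m$ of degree below $t'+J$ that maps $a_i$ to the $i$-th anchor and for which
$$\rho_\mu(\tau,u)=\gamma(\tau)+uy$$
maps each parameter to its meeting point. The *surface* of $\mu$ consists of $z$, $y$, $\gamma$ and the requests used for the anchors. It does not record the parameters.

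**Step 3: labels and requests.** Let $W_\mu$ consist of the polynomials $\lambda(\tau,u)$ of total degree at most $d(t'+J)$ and degree at most $d$ in $u$ whose values at $(a_1,0),\dots,(a_t,0)$ pass the check $z$. We write $\lambda$ as the string of the $q^3$ bits $\psi(\lambda(w))$, for $w\in F^2$ and linear $\psi:F\to\mathbb F_2$.

Let $\alpha$ be below $\mu$ and $\beta$ not below $\mu$.

- If $\beta$ is below $\nu$, the request $I^\mu_{\alpha\beta}$ selects the bits of $\varphi_{\alpha\beta}(\lambda(w_{\alpha\beta}))$.
- Otherwise it selects the bits $\psi_1(\lambda(a_i,0))$ for the anchors that came from $I^\nu_{\alpha\beta}$. Here $\psi_1$ is a fixed linear map with $\psi_1(1)=1$.

The *history* of a node consists of the node and the surfaces on the path from the root to it. The site at position $\alpha$ is the history of $\alpha$, and its label set is $W_\alpha$. Labels at $\alpha$ and $\beta$ are compatible if the requests $I^\alpha_{\alpha\beta}$ and $I^\beta_{\beta\alpha}$ select the same bits from them.

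A string $x\in W_\nu$ *induces* the string $g_x\circ\rho_\mu\in W_\mu$ at each child $\mu$, and hence a string at every node below $\nu$. Inducing preserves the bits selected by the requests of $\nu$.

### 4.3 Proof of Proposition 2

**Size.** At each depth let $q$ be the least power of two above $c\,dt$, for a large constant $c$. At depths $0$ and $1$ use Lemma 3(i). At depth $0$ we have $q=\operatorname{polylog}s$ and $q^m=s^{O(1)}$.

The sets $W_\mu$ are accepted by circuits of size $q^{O(1)}$. So the circuits at depth $1$ have size $\operatorname{polylog}s$, and those at depth $2$ have size $(\log\log s)^{O(1)}$. At depth $2$ use Lemma 3(ii). There $q$ is constant and $q^m=s^{o(1)}$.

A test involves a constant number of choices from sets of polynomial size. The labels have constant length if $\ell=3$, and polylogarithmic length if $\ell=1$.

**Property 1.** Call a label true if it is induced by the satisfying input. Let the paths to $\alpha$ and $\beta$ separate at $\nu$, and let $x\in W_\nu$ be the string induced there. Both requests then select $\varphi_{\alpha\beta}(g_x(p_{\alpha\beta}))$, so the true labels are compatible.

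It remains to prove property 2. Fix the lists and the site $v_0$.

**Conditioning on $v_0$.** We first record a consequence of interpolation.

(I) *Fix all data from which a surface is built, except one meeting point and its parameter. If these two are uniform and independent, then the surface is independent of that parameter.*

Indeed, for each value of the parameter, $\gamma$ is uniform among the curves that satisfy the remaining conditions. In the same way, if all $J$ meeting points are uniform, then $\gamma$ is uniform among the curves through the anchors, independently of all parameters.

Call the non-root nodes on the path to the position of $v_0$ *pinned*. For a pinned node we may therefore choose $z$, $y$, the parameters, and the values of $\gamma$ at $J$ fixed elements other than the $a_i$, all independently. Its meeting points are then defined as the images of the parameters.

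In this description, the event that the test contains $v_0$ fixes exactly the following choices:

- $z$, $y$ and the $J$ values of $\gamma$ for every pinned node;
- $w_{\alpha\beta}$ and $\varphi_{\alpha\beta}$, chosen at a node $\nu$, whenever $\alpha$ lies below a pinned grandchild of $\nu$.

We condition on this event. We also fix all points $p_\nu$ arbitrarily; if $\nu$ has a pinned child, we do so by fixing that child's parameter. All other choices remain independent and uniform. Under this conditioning we have a second independence property.

(II) *Given the history of a node $\nu$, its requests are mutually independent.*

The requests $I^\nu_{\alpha\beta}$ with $\beta$ not below the parent of $\nu$ are constant. The others are determined by $(w_{\alpha\beta},\varphi_{\alpha\beta})$, which proves (II) for pinned $\nu$. For unpinned $\nu$, condition first on the history of its parent. The triples $(p_{\alpha\beta},w_{\alpha\beta},\varphi_{\alpha\beta})$ are then independent of each other and of the remaining data of the surface. Prescribing the surface imposes a separate condition $\rho_\nu(w_{\alpha\beta})=p_{\alpha\beta}$ on each triple, and this preserves independence.

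**The induction.** Let $\Omega_j$ be the family of the points $p_{\alpha\beta}$ chosen at depth at least $j$ for two unpinned children. It is independent of all choices at smaller depths. A *witness below $\nu$* is defined like a witness, using the subtree at $\nu$. Put $\varepsilon'=\varepsilon/(2r^9)$.

We define at most $2r^9$ bad events, each of probability at most $\varepsilon'$. For every node $\nu$ of depth $j$ we also define a list $\Lambda_\nu\subseteq W_\nu$ such that:

- $\Lambda_\nu$ is determined by the history of $\nu$ and by $\Omega_j$;
- $|\Lambda_\nu|\le L_j$, where $L_j$ does not depend on the fields or on the constants $b$;
- if no bad event occurs, every witness below $\nu$ that consists of listed labels is induced by a member of $\Lambda_\nu$.

At the root the last statement is property 2. At the positions we take the given lists.

Let $\nu$ be an inner node of depth $j$, and write $L'=L_{j+1}$. Condition on the history of $\nu$ and on $\Omega_{j+1}$. The list of each child is now a function of its surface. Put $\zeta=2Jd(t'+J)/q$. By Schwartz–Zippel, two different polynomials of degree at most $d(t'+J)$ agree at a uniform parameter with probability at most $\zeta$.

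*Defining the list.* Take an ordered pair of positions $\alpha,\alpha'$ below different unpinned children $\mu,\mu'$. Abbreviate
$$p=p_{\alpha\alpha'},\quad \varphi=\varphi_{\alpha\alpha'},\quad w=w_{\alpha\alpha'},\quad w'=w_{\alpha'\alpha}.$$
Condition on the family $\omega$ of all other meeting points shared by $\mu$ and $\mu'$. Given $p$, the surface of $\mu$ together with $w$ is independent of the surface of $\mu'$ together with $w'$. This holds because, by (II), they are built from disjoint families of independent data.

Let $V=\{\lambda'(w'):\lambda'\in\Lambda_{\mu'}\}$, and let $\eta,\delta>0$ be small constants. Call an element of $F$ *popular at $p$* if, given $p$, it belongs to $V$ with probability at least $\eta$. At most $L'/\eta$ elements are popular at each point. So there are $\lceil L'/\eta\rceil$ functions $P_i:F^m\to F$ whose values at each point include all popular elements.

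Let $\Gamma=\Gamma_{\alpha\alpha'}$ be the union of the sets that Lemma 4 gives for these functions. It has size $O(L'/(\eta\delta))$ and is determined by $\omega$, $\Omega_{j+1}$ and the history of $\nu$. Define
$$\Lambda_\nu=\{x\in W_\nu: g_x\in\Gamma_{\alpha\alpha'}\text{ for some pair }\alpha,\alpha'\}.$$

*The first bad event.* For the pair $\alpha,\alpha'$, this is the event that some $\lambda\in\Lambda_\mu$ and $\lambda'\in\Lambda_{\mu'}$ satisfy $\varphi(\lambda(w))=\varphi(\lambda'(w'))$, although $\lambda$ is not of the form $g_x\circ\rho_\mu$ with $g_x\in\Gamma$.

By (I), $w$ is independent of the surface of $\mu$. If the event occurs, one of the following happens.

1. Two different values $\lambda(w),\lambda'(w')$ have the same image under $\varphi$. This has probability at most $L'^2\,2^{-b}$.
2. Some $\lambda(w)$ lies in $V$ but is not popular at $p$. By conditional independence this has probability at most $L'\eta$.
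3. Some $\lambda(w)$ equals some $P_i(p)$ but differs from $g(p)$ for all $g\in\Gamma$. Write $w=(\tau,u)$. The pair $(\gamma(\tau),y)=(p-uy,y)$ is uniform, and $u$ is independent of $\tau$ and the surface. Lemma 4 with $Q=\lambda(\tau,\cdot)$ bounds the probability by $L'\lceil L'/\eta\rceil\delta$.
4. Some $\lambda$ agrees at $w$ with a different polynomial $g\circ\rho_\mu$, $g\in\Gamma$. This has probability at most $L'|\Gamma|\zeta$.
5. Some $g\in\Gamma$ that is not of the form $g_x$ has $g\circ\rho_\mu\in W_\mu$. Then $g$ passes the check of $\mu$, which is independent of $\Gamma$. This has probability at most $3d|\Gamma|/q$.

*The second bad event.* Keep $\alpha,\alpha'$ and $\Gamma$. Let $\alpha''$ be a position below a child $\mu''$ of $\nu$, of one of two kinds:

- $\alpha''=\alpha'$; or
- $\mu''\notin\{\mu,\mu'\}$, and $\alpha''$ is not below a pinned child of $\mu''$.

The bad event is that, for some $\lambda''\in\Lambda_{\mu''}$ and $g\in\Gamma$, the polynomials $\lambda''$ and $g\circ\rho_{\mu''}$ differ, but their values at $w_{\alpha''\alpha}$ have the same image under $\varphi_{\alpha\alpha''}$.

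The pair $(w_{\alpha''\alpha},\varphi_{\alpha\alpha''})$ is uniform and independent of $\omega$ and the surface of $\mu''$ taken together. For unpinned $\mu''$ this follows from (I). For pinned $\mu''$ it holds because the conditioning does not fix this pair. So the event has probability at most $L'|\Gamma|(\zeta+2^{-b})$.

*The constants.* Working upwards through the depths, choose $\eta$, then $\delta$, then $b$. The bound $L_j$ depends only on $r,L',\eta,\delta$. After these choices the numbers $t'-t$ are fixed, and we choose $c$ last. Since $\zeta$ and $d/q$ are $O(1/c)$, every bad event can be given probability at most $\varepsilon'$. The events are indexed by pairs and triples of positions, so there are at most $2r^9$ of them.

*The inductive step.* Suppose that no bad event occurs, and take a witness below $\nu$ that consists of listed labels. It uses three children $\mu,\mu',\mu''$, and we may assume that the first two are unpinned. By induction its three parts are induced by some $\lambda\in\Lambda_\mu$, $\lambda'\in\Lambda_{\mu'}$ and $\lambda''\in\Lambda_{\mu''}$.

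Choose positions $\alpha,\alpha',\alpha''$ of the witness below these children, with $\alpha''$ not below a pinned child of $\mu''$. This is possible because either $\mu''$ has no children or the witness uses three of them.

Compatibility at $\alpha,\alpha'$ says that $\varphi(\lambda(w))=\varphi(\lambda'(w'))$. As the first bad event does not occur, $\lambda=g_x\circ\rho_\mu$ for some $g_x\in\Gamma_{\alpha\alpha'}$. Compatibility at $\alpha,\alpha''$ now gives
$$\varphi_{\alpha\alpha''}\big(\lambda''(w_{\alpha''\alpha})\big)=\varphi_{\alpha\alpha''}\big(g_x(p_{\alpha\alpha''})\big)=\varphi_{\alpha\alpha''}\big((g_x\circ\rho_{\mu''})(w_{\alpha''\alpha})\big).$$
As the second bad event does not occur, $\lambda''=g_x\circ\rho_{\mu''}$. The same argument with $\alpha'$ in place of $\alpha''$ gives $\lambda'=g_x\circ\rho_{\mu'}$. So the whole witness is induced by $x\in\Lambda_\nu$. ∎

## 5 Functions of Degree Two and Three

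In this section $k$ is part of the input. The first proof adapts the argument for $k$-submodular terms [TZ, KTZ] to terms that need not be $k$-submodular.

**Theorem 2.** *A $k$-submodular function of degree two can be minimized in polynomial time.*

*Proof.* Write
$$f(T)=f(\mathbf 0)+\sum_i\theta_i(T_i)-\sum_{i<j}w_{ij}(T_i,T_j),$$
where every term in the sums vanishes when one of its arguments is $\mathbf o$. Put $w_{ji}(c,a)=w_{ij}(a,c)$. Submodularity on orthants gives $w_{ij}\ge0$.

For distinct leaves $a,a'$ let $M_{ij}(a,a')=\max_c\,(w_{ij}(a,c)+w_{ij}(a',c))$, and let $M_{ij}$ be zero on all other pairs. Apply (1) with the other coordinates chosen to attain these maxima. This gives, for all $T,U$,
$$\theta_i(T_i)+\theta_i(U_i)-\theta_i(T_i\sqcap U_i)-\theta_i(T_i\sqcup U_i)\ge\sum_{j\ne i}M_{ij}(T_i,U_i). \tag{3}$$
Writing $w_{ij}(T)$ for $w_{ij}(T_i,T_j)$, we also have
$$w_{ij}(T)+w_{ij}(U)-w_{ij}(T\sqcap U)-w_{ij}(T\sqcup U)\le M_{ij}(T_i,U_i)+M_{ji}(T_j,U_j). \tag{4}$$
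To see this, consider in which of the coordinates $i,j$ the vectors $T,U$ have distinct leaves. If in neither, the left-hand side is at most zero. If only in $i$, it is at most $M_{ij}(T_i,U_i)$, and likewise for $j$. If in both, then $w_{ij}(T)\le M_{ij}(T_i,U_i)$ and $w_{ij}(U)\le M_{ji}(T_j,U_j)$.

Consider the linear program over distributions $\pi_i$ on $\mathfrak T$ and $\pi_{ij}$ on $\mathfrak T^2$ with consistent marginals, which minimizes the sum of the expected terms. Given a feasible $\pi$, apply $\sqcap$ to two independent samples from each distribution. This gives a feasible solution $\pi^\sqcap$; define $\pi^\sqcup$ likewise. Taking expectations in (3) and (4), the terms $M_{ij}$ cancel, and
$$\operatorname{cost}(\pi^\sqcap)+\operatorname{cost}(\pi^\sqcup)\le2\operatorname{cost}(\pi).$$

So if $\pi$ is optimal, then so is $\pi^\sqcap$. The iterates of this operation converge to the point mass at $T$, where $T_i=a$ if $\pi_i$ is concentrated on the leaf $a$, and $T_i=\mathbf o$ otherwise. This $T$ attains the value of the relaxation and therefore minimizes $f$. ∎

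**Theorem 3.** *If $k$-submodular functions of degree three can be minimized in polynomial time, then every problem in NP has a randomized algorithm running in time $2^{\operatorname{polylog}n}$.*

*Proof.* Let $C$ have at most one satisfying input. Use the test system of Section 4 with $\ell=1$, $r=200$, $L=2$ and $\varepsilon=r^{-2}$. The coordinates of $f$ are the sites, and the leaves are the bit strings of length $q^3$.

In a test, call two labels *friends* if they take the same value at their parameters of the common point $p_\nu$, where $\nu$ is the root. A leaf outside $W_v$ has no friends. Given the site, its parameter of $p_\nu$ is uniform. For large $c$, two different labels of a site $v$ therefore take the same value there in at most $\varepsilon N_v$ tests.

Define the reward $R_e(T)$ of a test $e$ as follows:

- add $1$ for each pair of friends;
- subtract $1/(4r)$ for each triple of friends that is a witness;
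- subtract $1/r$ for each other triple of friends.

Put
$$f(T)=91\sum_{v:\,T_v\ne\mathbf o}N_v-\sum_{e\in\mathfrak E}R_e(T).$$
This function has degree three. A second difference of $R_e$ in an orthant is either zero or at least $1-(r-2)/r$. So $f$ is submodular on orthants.

To check (1), take distinct leaves $a,a'$ at $v$, where $a'$ is not true. List these two at $v$ and the current leaf at every other site, omitting leaves that are not labels. In all but $2\varepsilon N_v$ of the tests containing $v$, the leaf $a'$ lies in no listed witness and $a,a'$ have no common friend. Suppose they have $n_1$ and $n_2$ friends in such a test, so that $n_1+n_2\le r$. Their marginal rewards sum to at most
$$n_1-\frac1{4r}\binom{n_1}2+n_2-\frac1r\binom{n_2}2\le n_1+n_2-\frac{(n_1+n_2)^2}{10r}+\frac12\le180.5 .$$
In the other tests the sum is at most $2r$. The average is below $2\cdot91$, so $f$ is $k$-submodular.

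If $C$ is satisfiable, the true labels give the value $91r-\binom r2+\frac1{4r}\binom r3=-58.25$ per test.

Suppose that $C$ is unsatisfiable. In a test without a witness, a class of $j\le r$ friends earns $\binom j2-\frac1r\binom j3\le jr/3$. A test with a witness earns at most $r^2$, and by Proposition 2 there are at most $\varepsilon\sum_{T_v\ne\mathbf o}N_v$ such tests. Since $r/3+1<91$, we have $f\ge0$.

The construction takes quasi-polynomial time, and the Valiant–Vazirani map completes the proof. ∎

## 6 The $k$-Submodular Polyhedron

For a $k$-submodular $f$ with $f(\mathbf 0)=0$, the polyhedron of [HK] is
$$P(f)=\Big\{x\in\mathbb R^{n\times\mathfrak L}\ \Big|\ \sum_{i:\,T_i\ne\mathbf o}x_{iT_i}\le f(T)\ \text{ for all }T,\quad x_{ia}+x_{ia'}\le0\ \text{ for all }i\text{ and }a\ne a'\Big\}.$$
It is *well-characterized* if membership has certificates that can be verified in polynomial time.

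**Corollary 2.** *Let $k\ge3$. Suppose that a polynomial-time verifier, given a $k$-submodular $f$ of degree at most $D$, accepts some certificate exactly when $0\in P(f)$. Then $\mathrm{coNP}\subseteq\mathrm{AM}$, and the polynomial hierarchy collapses.*

*Proof.* We have $0\in P(f)$ exactly when $f\ge0$. Given a circuit, Arthur applies the Valiant–Vazirani map polynomially many times and applies Theorem 1 to each result. Merlin must certify $0\in P(f)$ for all resulting functions.

If the circuit is unsatisfiable, he can do so. If it is satisfiable, then with high probability one of the circuits has exactly one satisfying input, and its function has no certificate. Hence $\mathrm{coNP}\subseteq\mathrm{AM}$, which implies the collapse [BHZ]. ∎

Thus, unless the hierarchy collapses, the Min-Max-Theorem of [HK] cannot be turned into efficiently checkable certificates of optimality.

## 7 Relation to Tree-Submodular Functions

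In a rooted tree, let $a\sqcap a'$ and $a\sqcup a'$ be the two middle nodes of the path from $a$ to $a'$, the first being the one closer to the root. They coincide if the path has even length. Functions satisfying the submodular inequality for these operations are *strongly tree-submodular*. If every node has at most two children, they can be minimized in polynomial time [Kol].

**Corollary 3.** *Fix a rooted tree in which some node has at least three children. Unless $\mathrm{NP}=\mathrm{RP}$, strongly tree-submodular functions of degree at most $D$ on its powers cannot be minimized in polynomial time.*

*Proof.* The node and three of its children form a star $\mathfrak T$. Let $\pi$ map each node to the nearest node of $\mathfrak T$. For $f$ from Theorem 1 and $M\ge\max(1,4\max|f|)$, put
$$f'(T)=f(\pi(T))+M\sum_i\operatorname{dist}(T_i,\mathfrak T)^2 .$$
Then $\min f'=\min f$.

Suppose that, for each $i$, the nodes $T_i,U_i$ both lie in $\mathfrak T$ or have distance at most one. Then $\pi$ commutes with both operations and the distance terms cancel. The inequality for $f'$ follows from that for $f$.

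Otherwise some path from $T_i$ to $U_i$ has length at least two and is not contained in $\mathfrak T$. The squared distance is convex along every path and is not affine along this one. So the distance terms provide a slack of at least $M$, which covers the four values of $f$. ∎

## 8 Discussion

For $k\le2$, the $k$-submodular inequality alone makes minimization tractable. For $k\ge3$ it does not, unless $\mathrm{NP}=\mathrm{RP}$, even when the function is written out in local terms. This is so although the Lovász extension of a $k$-submodular function is convex on a CAT(0) space [Hir].

Our hardness results are conditional, and for bounded degree this cannot be avoided. Such a function can be interpolated from polynomially many values, so the obstacle is computational.

Two questions remain. The constant $D$ in Theorem 1 is very large, and we do not know the least hard degree for fixed $k$. We also do not know whether the randomized isolation step can be removed, which would give hardness under $\mathrm P\ne\mathrm{NP}$.

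## References

- [ALMSS] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.
- [AS] S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM* 45, 1998.
- [BGS] M. Bellare, O. Goldreich, M. Sudan. Free bits, PCPs, and nonapproximability: towards tight results. *SIAM J. Comput.* 27, 1998.
- [BHZ] R. Boppana, J. Håstad, S. Zachos. Does co-NP have short interactive proofs? *Inform. Process. Lett.* 25, 1987.
- [BS] E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.* 38, 2008.
- [DH] I. Dinur, P. Harsha. Composition of low-error 2-query PCPs using decodable PCPs. *SIAM J. Comput.* 42, 2013.
- [DV] S. Dobzinski, J. Vondrák. From query complexity to computational complexity. *STOC*, 2012.
- [FI] S. Fujishige, S. Iwata. Bisubmodular function minimization. *SIAM J. Discrete Math.* 19, 2005.
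- [GK] I. Gridchyn, V. Kolmogorov. Potts model, parametric maxflow and $k$-submodular functions. arXiv:1310.1771.
- [GLS] M. Grötschel, L. Lovász, A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. *Combinatorica* 1, 1981.
- [GRR] T. Gur, G. Ramnarayan, R. Rothblum. Relaxed locally correctable codes. *ITCS*, 2018.
- [Hir] H. Hirai. Discrete convex functions on graphs and their algorithmic applications. arXiv:1706.09106.
- [HK] A. Huber, V. Kolmogorov. Towards minimizing $k$-submodular functions. arXiv:1309.5469.
- [HKSS] P. Harsha, M. Kumar, R. Saptharishi, M. Sudan. An improved line-point low-degree test. arXiv:2311.12752.
- [IWY] Y. Iwata, M. Wahlström, Y. Yoshida. Half-integrality, LP-branching and FPT algorithms. arXiv:1310.2841.
- [Kol] V. Kolmogorov. Submodularity on a tree: unifying $L^\natural$-convex and bisubmodular functions. arXiv:1007.1229.
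- [KTZ] V. Kolmogorov, J. Thapper, S. Živný. The power of linear programming for general-valued CSPs. arXiv:1311.4219.
- [ML] A polynomial time algorithm for minimizing submodular functions on modular lattices. arXiv:2612.47210.
- [MR] D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. *J. ACM* 57, 2010.
- [Par] O. Paradise. Smooth and strong PCPs. *ITCS*, 2020.
- [Qi] L. Qi. Directed submodularity, ditroids and directed submodular flows. *Math. Programming* 42, 1988.
- [TZ] J. Thapper, S. Živný. The power of linear programming for valued CSPs. *FOCS*, 2012.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47, 1986.
- [WZ] J. Ward, S. Živný. Maximizing $k$-submodular functions and beyond. arXiv:1409.1399.
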